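\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathscr W}
\newcommand{\Cond}{\mathbf{Cond}}
\newcommand{\Bor}{\mathbf{Bor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\newcommand{\Ext}{\operatorname{Ext}}

\title{The condensed closure of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the smallest class of condensed vector spaces that contains the Banach spaces and is stable under limits, colimits and extensions. Its free objects are the spaces of atomic measures $\sum_n a_n\delta_{s_n}$ such that
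$$
\sum_n |a_n|\,\big|\log|a_n|\big|^k<\infty\qquad\text{for every }k\geq0 .
$$
They define an analytic ring structure on $\R$ which is strictly finer than the liquid structures of Clausen and Scholze, and is in fact the finest of all. The quasi-Banach spaces in this class are exactly those in the Serre closure of Banach spaces.

The proof rests on a vanishing theorem for higher extension groups, obtained by splitting each cycle along a prefix code adapted to it. The same argument produces a continuum of further analytic structures, gives a short proof that the liquid ones are analytic, and shows that all higher quasi-Banach extensions of Banach spaces can be realized inside the Serre closure.
\end{abstract}

\maketitle

\section{Introduction}

An extension of two Banach spaces need not be locally convex \cite{kalton78, ribe}. A class of spaces that contains the Banach spaces and is suitable for homological algebra must therefore contain something else, and one would like to know exactly what.

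In the category $\mathbf Q$ of quasi-Banach spaces the answer was found recently by Cabello S\'anchez, Castillo, Mart\'inez-Boh\'orquez and Navarro Garmendia \cite{serre}. Let $\langle\mathbf B\rangle$ be the Serre closure of the class $\mathbf B$ of Banach spaces, that is, its closure under subspaces, quotients and extensions. They prove that $X\in\langle\mathbf B\rangle$ if and only if the constants
$$
c(n;X)=\sup\frac{\|x_1+\dots+x_n\|}{\|x_1\|+\dots+\|x_n\|}
$$
grow at most like a power of $\log n$, and if and only if $X$ is a quotient of an Orlicz space $\ell(I,f_k)$, where $f_k(t)\sim t\log^k(1/t)$ near zero.

The category $\mathbf Q$ is not Abelian, and it lacks infinite limits and colimits. The category $\Cond$ of condensed real vector spaces of Clausen and Scholze \cite{condensed} has neither defect, and the same question can be asked there. Let $\overline{\mathbf B}$, the \emph{condensed closure} of Banach spaces, be the smallest full subcategory of $\Cond$ that contains $\mathbf B$ and is stable under limits, colimits and extensions.

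The main theorem on liquid vector spaces \cite[Theorem 6.5]{analytic} gives an upper bound for $\overline{\mathbf B}$. It says that, for each $0<p\leq1$, the spaces $\M_{<p}(S)$ of measures that are $q$-summable for some $q<p$ define an \emph{analytic ring structure} on $\R$. It follows that every object of $\overline{\mathbf B}$ is $1$-liquid. In this paper we compute $\overline{\mathbf B}$, which turns out to be smaller.

For a Stonean (compact, extremally disconnected) space $S$, let $\M_{\log}(S)$ be the space of atomic measures $\mu$ on $S$ such that
$$
\sum_{s\in S}|\mu\{s\}|\,\big(1+\big|\log|\mu\{s\}|\big|\big)^k<\infty\qquad(k=1,2,\dots).
$$
It is a condensed space: a map from $T$ to $\M_{\log}(S)$ is a weak* continuous family of measures on which each of these sums is bounded.

\begin{theorem*}
For a condensed vector space $V$ the following are equivalent:
\begin{enumerate}
\item $V$ belongs to the condensed closure $\overline{\mathbf B}$.
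\item Every map from a Stonean space $S$ to $V$ extends uniquely to a morphism $\M_{\log}(S)\to V$.
\item $V$ is the cokernel of a morphism between direct sums of spaces $\M_{\log}(S)$.
\end{enumerate}
Moreover:
\begin{itemize}
\item[(a)] $(\R,\M_{\log})$ is an analytic ring. In particular, $\Ext^n(\M_{\log}(S),V)=0$ for all $n\geq1$, all Stonean $S$ and all $V\in\overline{\mathbf B}$.
\item[(b)] It is the finest analytic ring structure on $\R$: the objects of $\overline{\mathbf B}$ are complete for every such structure.
\item[(c)] A quasi-Banach space belongs to $\overline{\mathbf B}$ if and only if it belongs to $\langle\mathbf B\rangle$.
\end{itemize}
\end{theorem*}

Thus the real numbers carry a canonical analytic structure, which involves no choice of exponent, and the class found in \cite{serre} is its quasi-Banach part. To our knowledge, no analytic structure finer than the $1$-liquid one was known.

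The difficult implication is $(1)\Longrightarrow(2)$. Estimates for quasilinear maps control $\Ext^1$ with values in a concrete space, but once cokernels are allowed the higher groups intervene. We deal with all degrees in Section~\ref{sec:filling}. The idea is to prove that a homology group vanishes, instead of a cohomology group. Cycles can then be filled one at a time, each along a binary tree that suits it, and no compatibility between the trees is needed. This takes place in a setting with bounded sets but no topology. Section~\ref{sec:topology} restores the topology, which is possible because our measures are atomic. The implication $(3)\Longrightarrow(1)$ is proved in Section~\ref{sec:entropy}. The background is collected in Section~\ref{sec:background}. Section~\ref{sec:misc} contains further consequences, two of which concern quasi-Banach spaces only.

Our closest predecessors are \cite{serre} and \cite{analytic}. The use of $x\log|x|$ to define a \emph{linear} map into a condensed quotient comes from \cite[Lecture V]{analytic}, where it is derived from the constructions of Ribe and of Kalton and Peck \cite{ribe, kalton-peck}. In the lowest degree, the device of ordering additions according to the sizes of the terms is due to Kalton \cite{kalton78, kalton81}. The homotopy of Lemma~\ref{lem:homotopy} is a homogeneous version of a standard one for the Breen--Deligne resolution, which is also central in \cite{analytic}. The proof of the liquid theorem given there passes through rings of arithmetic Laurent series, and its difficulty prompted the formal verification proposed in \cite{lte}. Our argument does not use that theorem. It stays over $\R$, and it yields the analyticity of $\M_{<p}$ as a special case.

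\section{Sequence spaces, bounded families and continuous families}\label{sec:background}

Scalars are real, and $f\lesssim g$ means that $f\leq Cg$ for some constant $C$. We fix $0<p\leq 1$; the Theorem corresponds to $p=1$. As is customary in condensed mathematics, we also fix an uncountable strong limit cardinal, as large as we please. Index sets and concrete spaces are assumed to have smaller cardinality.

\subsection{Weights and scales}
A \emph{weight} is a continuous, nondecreasing, unbounded function $w:[1,\infty)\to[1,\infty)$ with $w(1)=1$ and $w(st)\leq w(s)w(t)$. A \emph{distribution} on a set $I$ is a family $\pi_i\geq0$ with $\sum_i\pi_i\leq1$. For $x\in\R^I$ put
$$
\|x\|_w^p=\inf_\pi\sum_{i\in I}|x_i|^p\,w(1/\pi_i),
$$
where $\pi$ runs over the distributions, $w(\infty)=\infty$ and $0\cdot\infty=0$. The sum is lower semicontinuous in $(x,\pi)$ for pointwise convergence, and the distributions form a compact set. Hence the infimum is attained and $\|\cdot\|_w$ is lower semicontinuous.

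Let $\ell_w(I)=\{x:\|x\|_w<\infty\}$. The functional $\|\cdot\|_w$ is homogeneous, increases with $|x|$, dominates $\|\cdot\|_p\geq\|\cdot\|_1$, and equals $1$ on the unit vectors $e_i$.

\begin{lemma}\label{lem:compose}
If $a\in\ell_w(J)$ and $x_j\in\ell_w(I)$, then $\|\sum_ja_jx_j\|_w\leq\|a\|_w\sup_j\|x_j\|_w$.
\end{lemma}

\begin{proof}
Let $(\pi_j)_j$ be optimal for $a$ and $(\pi_{ji})_i$ optimal for $x_j$. Then $\rho_i=\sum_j\pi_j\pi_{ji}$ is a distribution, and $w(1/\rho_i)\leq w(1/\pi_j)w(1/\pi_{ji})$ for every $j$. Combine this with $|\sum_ja_jx_{ji}|^p\leq\sum_j|a_j|^p|x_{ji}|^p$.
\end{proof}

In particular $\|\cdot\|_w$ is a quasinorm, and it does not increase when coordinates are merged by adding them. The finitely supported vectors are dense in $\ell_w(I)$.

Write $u\prec w$ if $(1+\log t)\,u(t)^3\lesssim w(t)$. A \emph{scale} is a nonempty set $\W$ of weights such that for all $w,w'\in\W$ there is $u\in\W$ with $u\prec w$ and $u\prec w'$. Given a scale, we put
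$$
E(I)=\bigcup_{w\in\W}\ell_w(I).
$$
A set of vectors is \emph{bounded} for $\W$ if some $\|\cdot\|_w$, with $w\in\W$, is bounded on it.

For instance, the weights $t^\varepsilon$, $\varepsilon>0$, form the \emph{liquid scale}. By H\"older's inequality, the quasinorm associated with $t^\varepsilon$ is that of $\ell_q$, where $q=p/(1+\varepsilon)$. So in this case $E(I)=\bigcup_{q<p}\ell_q(I)$.

For our main example put, for $k>0$,
$$
w_k(t)=(1+\log t)^k,\qquad N_k(x)=\sum_i|x_i|^p\big(1+\big|\log|x_i|\big|\big)^k,
$$
and let $\W_{\log}$ be the set of all weights $w$ such that $w_k\lesssim w$ for each $k$.

\begin{lemma}\label{lem:log}
Let $B$ be a set of vectors, possibly with different index sets.
\begin{itemize}
\item[(a)] $\|\cdot\|_{w_k}$ is bounded on $B$ if and only if $N_k$ is. Thus $\ell_{w_k}(I)=\ell(I,f_k)$ when $p=1$.
\item[(b)] $\W_{\log}$ is a scale, and $B$ is bounded for it if and only if every $N_k$ is bounded on $B$.
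\end{itemize}
\end{lemma}

\begin{proof}
(a) Either condition gives $c\geq1$ such that $\|x\|_p^p\leq c$ on $B$. If $N_k$ is bounded, use the distribution $\pi_i=|x_i|^p/c$. The converse follows from
$$
y^p(1+|\log y|)^k\lesssim y^pw_k(1/\pi)+\pi\qquad(0<y^p\leq c,\quad 0<\pi\leq1).
$$
Indeed, if $y^p\geq\pi^2$, then $|\log y|\lesssim 1+\log(1/\pi)$. Otherwise the left-hand side is $\lesssim y^{p/2}<\pi$.

(b) Given constants $1\leq C_1\leq C_2\leq\cdots$, the function
$$
w(t)=\prod_{j\geq1}\Big(1+\frac{\log t}{2^jC_j}\Big)
$$
belongs to $\W_{\log}$. Every set of $k$ indices contains an index $j\geq k$. Expanding the product, we therefore get
\begin{equation}\label{eq:diagonal}
w(t)\leq1+\sum_{k\geq1}c_k\frac{\log^kt}{C_k},\qquad\text{where}\quad 1+\sum_{k\geq1}c_k=\prod_{j\geq1}(1+2^{-j})<3 .
\end{equation}
Given $w',w''\in\W_{\log}$, choose the constants so that $\log^kt\leq C_k\min(w'(t),w''(t))$. Then $w\leq3\min(w',w'')$, and $u=w^{1/4}$ satisfies $u\prec w'$ and $u\prec w''$. So $\W_{\log}$ is a scale.

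If every $N_k$ is bounded on $B$, take $\pi_i=|x_i|^p/c$ and choose the constants so that $\sum_i|x_i|^p\log^k(1/\pi_i)\leq C_k$ on $B$. By \eqref{eq:diagonal}, $\|x\|_w^p\leq c+2$ on $B$. The converse follows from (a).
\end{proof}

For a quasi-Banach space $X$, let $c_p(n;X)$ be the least constant such that $\|\sum_{i\leq n}x_i\|^p\leq c_p(n;X)\sum_{i\leq n}\|x_i\|^p$. The next lemma is a cruder form of a summation lemma in \cite{serre}.

\begin{lemma}\label{lem:sum}
Suppose that $c_p(n;X)\lesssim w_k(n)$. If $l$ is large enough, every bounded family $(x_i)_{i\in I}$ in $X$ defines an operator $a\mapsto\sum_ia_ix_i$ from $\ell_{w_l}(I)$ to $X$, of norm $\lesssim\sup_i\|x_i\|$.
\end{lemma}

\begin{proof}
By the Aoki--Rolewicz theorem we may assume that $\|\cdot\|^\gamma$ is subadditive on $X$ for some $\gamma>0$. Let $\|x_i\|\leq1$, let $a$ be finitely supported with $\|a\|_{w_l}\leq1$, and let $\pi$ be optimal for $a$. The set $I_m=\{i:2^m\leq1/\pi_i<2^{m+1}\}$ has at most $2^{m+1}$ elements, and $\sum_{I_m}|a_i|^p\lesssim(1+m)^{-l}$. Hence $\|\sum_{I_m}a_ix_i\|^\gamma\lesssim(1+m)^{(k-l)\gamma/p}$, which is summable over $m\geq0$ if $l>k+p/\gamma$. Conclude by density.
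\end{proof}

Until the end of Section~\ref{sec:topology}, $\W$ is an arbitrary scale unless we say otherwise.

\subsection{Bornological spaces}
A \emph{bornological space} is a vector space with a family of ``bounded'' sets. This family contains the finite sets and is stable under subsets, finite unions, sums, and multiplication by bounded sets of scalars. We assume that no line is bounded. We do not assume any convexity.

These spaces sit in an Abelian category $\Bor$, a linear variant of Lawvere's bornological topos. An object of $\Bor$ is a contravariant functor $W$ from sets to Abelian groups that turns finite disjoint unions into products, together with a natural $\ell_\infty(J)$-module structure on each $W(J)$. Limits, colimits and exactness are computed separately for each $J$. A bornological space $M$ is identified with the functor
$$
J\longmapsto\{\text{bounded families }(x_j)_{j\in J}\text{ in }M\}.
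$$
Morphisms between such objects are the bounded linear maps.

Let $\R^{(I)}$ be the space of finitely supported vectors, in which a set is bounded if both the entries and the cardinalities of the supports are bounded. Then
$$
\Hom(\R^{(I)},W)=W(I).
$$
Indeed, a bounded family in $\R^{(I)}$ has the form $\sum_{m\leq r}a_m(j)e_{\lambda_m(j)}$, with $a_m\in\ell_\infty(J)$ and $\lambda_m:J\to I$. The morphism attached to $\xi\in W(I)$ sends it to $\sum_ma_mW(\lambda_m)\xi$. To see that this is well defined, split $J$ into finitely many pieces according to which of the $\lambda_m(j)$ coincide. So the $\R^{(I)}$ are compact projective generators, and $\Bor$ is the category of additive contravariant functors on them.

Let $\mathscr E$ be the additive category whose objects are sets and whose morphisms $J\to I$ are the bounded families $(x_j)_{j\in J}$ in $E(I)$. They are composed as matrices, which Lemma~\ref{lem:compose} permits. An \emph{$E$-module} is an additive contravariant functor on $\mathscr E$. It has an underlying object of $\Bor$. For the projective $E$-module represented by $I$, that object is $E(I)$.

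The forgetful functor has a left adjoint $L$, the extension of scalars. It preserves colimits and sends $\R^{(I)}$ to $E(I)$. As for modules over a ring, the derived functors $L_n$ can be computed from resolutions by \emph{flat} objects, by which we mean filtered colimits of objects $\R^{(I)}$.

\subsection{Condensed spaces}\label{sec:condensed}
A \emph{condensed vector space} is a contravariant functor $V$ from Stonean spaces to Abelian groups that turns finite disjoint unions into products, together with a natural $C(S)$-module structure on each $V(S)$. The elements of $V(S)$ are called maps from $S$ to $V$. Again, limits, colimits and exactness are computed separately for each $S$. A quasi-Banach space $X$ is identified with $S\mapsto C(S,X)$. The free objects $\R[S]$ are defined by $\Hom(\R[S],V)=V(S)$. Tensor products, internal $\iHom$ and $\Ext$ are always taken over $\R$.

We recall \cite[Definitions 7.1 and 7.4]{condensed}. Let $\mathcal N$ be a functor from Stonean spaces to $\Cond$ that turns finite disjoint unions into direct sums, with a natural morphism $\R[S]\to\mathcal N(S)$. We require this to be an isomorphism when $S$ is a point. Then $\mathcal N$ is an \emph{analytic ring structure on $\R$} if
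$$
R\iHom(\mathcal N(S),C)\longrightarrow R\iHom(\R[S],C)
$$
is an isomorphism for every $S$ and every complex $C=(\cdots\to C_1\to C_0)$ whose terms are direct sums of objects $\mathcal N(T)$. An object $V$ is \emph{complete} if $\Hom(\mathcal N(S),V)=V(S)$ for all $S$. For an analytic structure, the complete objects include the $\mathcal N(T)$ and are stable under limits, colimits, extensions and $\iHom(\R[S],-)$; see \cite[Proposition 7.5]{condensed}.

To construct our examples, regard the elements of $\ell_w(S)$ as atomic measures on the Stonean space $S$, with the topology of convergence on clopen sets. If $\mu$ is a finitely additive measure on the clopen sets and $\mathcal A$ is a finite clopen partition of $S$, write $\mu_{\mathcal A}=(\mu(A))_{A\in\mathcal A}$.

\begin{lemma}\label{lem:compact}
The ball of radius $c$ of $\ell_w(S)$ is compact. It consists of the finitely additive measures $\mu$ such that $\|\mu_{\mathcal A}\|_w\leq c$ for every $\mathcal A$.
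\end{lemma}

\begin{proof}
Let $D$ be the set of $a\in\ell_w(\N)$ with $\|a\|_w\leq c$ and $|a_1|\geq|a_2|\geq\cdots$. If $\pi$ is optimal for $a\in D$, at most $n$ indices have $\pi_i\geq1/n$. Hence $\sum_{i>n}|a_i|\leq c\,w(n)^{-1/p}$. Since $D$ is also closed and bounded in $\ell_1$, it is compact there. The ball is the image of $D\times S^{\N}$ under the continuous map $(a,s)\mapsto\sum_na_n\delta_{s_n}$, so it is compact.

Its elements satisfy the stated inequalities by Lemma~\ref{lem:compose}. Conversely, if $\mu$ satisfies them, the measures $\sum_{A\in\mathcal A}\mu(A)\delta_{s_A}$, with $s_A\in A$, lie in the ball and converge to $\mu$ as $\mathcal A$ is refined.
\end{proof}

Define $\M(S)\in\Cond$ by letting $\M(S)(T)$ be the space of families $(\mu_t)_{t\in T}$ in $E(S)$ that are bounded and continuous. The Dirac measures give a morphism $\R[S]\to\M(S)$. For the liquid scale we obtain $\M_{<p}$. For $\W_{\log}$ we write $\M_{p,\log}$; by Lemma~\ref{lem:log}, $\M_{1,\log}=\M_{\log}$.

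A bounded continuous family is bounded in variation, so it is weak* continuous. It follows that the matrix product of two such families is again continuous. The Stonean spaces, with $\M(S)(T)$ as the set of morphisms $T\to S$, thus form an additive category $\mathscr E_c$. An \emph{$\M$-module} is an additive contravariant functor on $\mathscr E_c$. It has an underlying condensed vector space, and the forgetful functor preserves limits and colimits. The projective module represented by $S$ is $\M(S)$.

\section{Filling cycles along prefix codes}\label{sec:filling}

The aim of this section is Proposition~\ref{prop:born}, which says that $E(I)$ behaves like a free object with respect to $E$-modules, in all degrees.

\subsection{A homogeneous resolution}
For a vector space $K$, let $P(K)$ be the algebraic direct sum of all one-dimensional subspaces of $K$. We write $[x]$ for the vector $x$ placed in the summand it spans, with $[0]=0$. Then $[\lambda x]=\lambda[x]$, and linear maps on $P(K)$ correspond to homogeneous maps on $K$. Let $d:P(K)\to K$ be given by $d[x]=x$.

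Starting from $K_0(M)=M$, put
$$
P_n(M)=P(K_n(M)),\qquad K_{n+1}(M)=\ker\big(d:P_n(M)\to K_n(M)\big).
$$
This gives a resolution
\begin{equation}\label{eq:resolution}
\cdots\longrightarrow P_2(M)\stackrel{d}\longrightarrow P_1(M)\stackrel{d}\longrightarrow P_0(M)\stackrel{d}\longrightarrow M\longrightarrow0 .
\end{equation}
A linear map $f$ induces a chain map $f_*$, with $f_*[\sigma]=[f_*\sigma]$, which is injective if $f$ is. Note that $K_n(M)=0$ for $n\geq1$ when $M$ is a line.

For a symmetric set $B\subset M$ containing $0$ and $r\in\N$, put $K_0(B,r)=B$ and
$$
K_{n+1}(B,r)=\big\{[\sigma_1]+\dots+[\sigma_r]:\ \sigma_m\in K_n(B,r),\ \sigma_1+\dots+\sigma_r=0\big\}.
$$
These sets are symmetric, contain $0$, and increase with $B$ and $r$. The following facts are immediate by induction:
\begin{itemize}
\item $K_n(tB,r)=tK_n(B,r)$ and $f_*K_n(B,r)\subset K_n(fB,r)$.
\item If $f$ fixes every point of $B$, then $f_*$ fixes every point of $K_n(B,r)$.
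\item Each element of $K_n(B,r)$ lies in $K_n(B_0,r)$ for some subset $B_0=\{0,\pm x_1,\dots,\pm x_{r^n}\}$ of $B$.
\end{itemize}

If $K$ is bornological, call a subset of $P(K)$ bounded if it is contained in a finite sum $[D]+\dots+[D]$ with $D$ bounded in $K$. Give kernels the induced bounded sets. If $M$ is bornological, the bounded sets of $K_n(M)$ are then the subsets of the $K_n(B,r)$ with $B$ bounded. The sections $\sigma\mapsto[\sigma]$ preserve boundedness, so \eqref{eq:resolution} is exact in $\Bor$. For quasinormed spaces, a linear map on $P_0(M)$ that is bounded on $K_1(M)$ is just a quasilinear map.

\begin{lemma}\label{lem:homotopy}
Given linear maps $f,g:M\to M'$, there are linear maps $h:P_n(M)\to P_{n+1}(M')$, $n\geq0$, such that
$$
dh+hd=(f+g)_*-f_*-g_*,
$$
where $h=0$ on $M$. If $\sigma\in K_n(B,r)$, then $h[\sigma]=[\eta]$ for some $\eta\in K_{n+1}(B',r+3)$, where $B'=fB\cup gB\cup(f+g)B$.
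\end{lemma}

\begin{proof}
The chain map $\Delta=(f+g)_*-f_*-g_*$ vanishes on $M$. Suppose that $h$ has been defined below degree $n$. For $\sigma\in K_n(M)$ put $\eta(\sigma)=\Delta[\sigma]-hd[\sigma]$. Then $d\eta(\sigma)=(\Delta-dh)d[\sigma]=0$, so $\eta(\sigma)\in K_{n+1}(M')$. Since $\eta$ is homogeneous, $h[\sigma]=[\eta(\sigma)]$ defines a linear map, and it satisfies the required identity.

If $\sigma\in K_n(B,r)$, then $\Delta[\sigma]$ is a sum of three brackets of elements of $K_n(B',r)$. The term $hd[\sigma]$ vanishes for $n=0$. For $n\geq1$ it is, by induction, a sum of $r$ brackets of elements of $K_n(B',r+3)$.
\end{proof}

\subsection{Completing the resolution}
Let $K$ be bornological and let $w$ be a weight. Inside the product of all the lines of $K$, consider the space $P^w(K)$ of sums
$$
z=\sum_ja_j[\sigma_j],\qquad\|a\|_w\leq1,\quad\sigma_j\in D,
$$
where $D$ is a bounded subset of $K$. These series converge absolutely in each coordinate. A subset of $P^w(K)$ is bounded if one $D$ serves for all its elements.

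A bounded linear map $g:P(K)\to P(K')$ extends to a bounded linear map $P^w(K)\to P^w(K')$ by $gz=\sum_ja_jg[\sigma_j]$. This does not depend on the representation of $z$: by absolute convergence it equals $\sum_\ell g(z_\ell)$, where the $z_\ell$ are the coordinates of $z$. For the same reason, the extension respects sums and compositions of maps.

\begin{lemma}\label{lem:flat}
$P(K)$ is flat, and $LP(K)=\bigcup_{w\in\W}P^w(K)$, a set being bounded if it is bounded in some $P^w(K)$. The map $Lg$ is the extension of $g$ just described.
\end{lemma}

\begin{proof}
Let $D\subset K$ be bounded and balanced, and let $\Lambda_D$ be the set of lines that meet $D\setminus\{0\}$. For $\ell\in\Lambda_D$ choose an endpoint $b_\ell$ of the segment $D\cap\ell$. Since $b_\ell\in2D$, the map $a\mapsto\sum_\ell a_\ell[b_\ell]$ is a bounded injection of $\R^{(\Lambda_D)}$ into $P(K)$. As $D$ grows, these spaces form a directed system whose transition maps are diagonal and injective. Every bounded family in $P(K)$ comes from one of them, so $P(K)$ is their colimit.

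Hence $LP(K)$ is the colimit of the spaces $E(\Lambda_D)$ along the same diagonal maps. Collecting the terms that lie on one line, by Lemma~\ref{lem:compose}, identifies this colimit with the stated union. On each $\R^{(\Lambda_D)}$ the map $g$ is given by a matrix, and $Lg$ is given by the same matrix.
\end{proof}

Fix a set $I$ and put $C_n^w=P^w(K_n(\ell_w(I)))$. We obtain a complex
$$
\cdots\longrightarrow C_1^w\stackrel{d}\longrightarrow C_0^w\stackrel{d}\longrightarrow\ell_w(I).
$$
Its last map, $\sum_ja_j[x_j]\mapsto\sum_ja_jx_j$, is bounded by Lemma~\ref{lem:compose}. A \emph{cycle} is an element $z\in C^w_n$, $n\geq0$, with $dz=0$. If $u\lesssim w$, then $C^w_n\subset C^u_n$.

\subsection{The main estimate}

\begin{proposition}\label{prop:fill}
Let $u\prec w$ and $n\geq0$. Every bounded set of cycles of $C_n^w$ is contained in the image under $d$ of a bounded subset of $C_{n+1}^u$.
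\end{proposition}

\begin{proof}
Each cycle in the set can be written $z=\sum_ja_j[\sigma_j]$, with $\|a\|_w\leq1$ and $\sigma_j\in K_n(B,r)$, where $r$ and the ball $B$ of $\ell_w(I)$ are fixed. We may assume that $z\neq0$ and that no $a_j$ vanishes.

Each $\sigma_j$ involves at most $r^n$ vectors of $B$ and their negatives. Let $x_j$ be the sum of the moduli of these vectors. After multiplying the whole set of cycles by a fixed constant, we have
$$
\sigma_j\in K_n([-x_j,x_j],r),\qquad\|x_j\|_w\leq1,
$$
where $[-x_j,x_j]$ is the order interval.

\smallskip\noindent\emph{The code.}
Let $(\pi_j)_j$ and $(\pi_{ji})_i$ be optimal for $\|a\|_w$ and $\|x_j\|_w$, and put $\rho_i=\sum_j\pi_j\pi_{ji}$. All the $x_j$ are supported in the countable set $I'=\{i:\rho_i>0\}$. For $i\in I'$ let
$$
m_i=1+\lfloor\log_2(1/\rho_i)\rfloor,\qquad\text{so that}\qquad\rho_i/2\leq2^{-m_i}<\rho_i .
$$
Lay intervals of lengths $2^{-m_i}$ side by side in $[0,1)$, starting at $0$, in order of decreasing length. They are disjoint dyadic intervals. They therefore define binary words $v_i$, of lengths $m_i$, none of which is a prefix of another. This is Shannon's code for $\rho$.

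Let $\mathcal T$ be the tree of all prefixes of the words $v_i$. Its leaves are the $v_i$; let $\mathcal T^\circ$ be the set of its other nodes. For a word $v$, let $I_v$ be the set of $i\in I'$ such that $v$ is a prefix of $v_i$, and let $R_v$ be multiplication by the indicator function of $I_v$. Then $R_v=0$ for $v\notin\mathcal T$, and
$$
R_v=R_{v0}+R_{v1}\qquad(v\in\mathcal T^\circ).
$$

\smallskip\noindent\emph{The cost of the code.}
Put $t_{jv}=\|R_vx_j\|_u$. We claim that
\begin{equation}\label{eq:cost}
\big\|(a_jt_{jv})_{j,v}\big\|_u\leq C,
\end{equation}
where $C$ depends only on $p$, $u$ and $w$. Each $i\in I'$ lies in exactly $m_i+1$ of the sets $I_v$. Hence
$$
\theta_{jv}=\sum_{i\in I_v}\frac{\pi_j\pi_{ji}}{m_i+1}
$$
is a distribution on the pairs $(j,v)$. When $x_{ji}\neq0$, put $s_{ji}=1/(\pi_j\pi_{ji})$. Since $s_{ji}\geq1/\rho_i$, we have
$$
m_i+1\leq2+\log_2s_{ji}\leq2s_{ji},\qquad\text{and so}\qquad1/\theta_{jv}\leq2s_{ji}^2\quad\text{if }i\in I_v .
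$$
Also $t_{jv}^p\leq\sum_{i\in I_v}x_{ji}^p\,u(1/\pi_{ji})\leq\sum_{i\in I_v}x_{ji}^p\,u(s_{ji})$. Using $u(2s^2)\leq u(2)u(s)^2$ and $u\prec w$, we obtain
\begin{align*}
\sum_{j,v}|a_j|^pt_{jv}^p\,u(1/\theta_{jv})
&\leq\sum_{j,i}|a_j|^px_{ji}^p\,(2+\log_2s_{ji})\,u(s_{ji})\,u(2s_{ji}^2)\\
&\lesssim\sum_{j,i}|a_j|^px_{ji}^p\,w(s_{ji})\\
&\leq\sum_j|a_j|^pw(1/\pi_j)\sum_ix_{ji}^p\,w(1/\pi_{ji})\leq1 .
\end{align*}
This proves \eqref{eq:cost}.

\smallskip\noindent\emph{The filling.}
Let $U$ be the unit ball of $\ell_u(I)$. The maps $R_v$, $R_{v0}$ and $R_{v1}$ send $[-x_j,x_j]$ into $t_{jv}U$. For $v\in\mathcal T^\circ$, let $h_v$ be the homotopy that Lemma~\ref{lem:homotopy} associates with the operators $R_{v0}$ and $R_{v1}$ on $\ell_u(I)$. By that lemma $h_v$ is bounded, so it extends to the spaces $C^u_n$, and
$$
h_v[\sigma_j]=t_{jv}[\eta_{jv}]\qquad\text{with }\eta_{jv}\in K_{n+1}(U,r+3).
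$$
By \eqref{eq:cost}, the element
$$
y=\sum_{v\in\mathcal T^\circ}h_vz=\sum_{v\in\mathcal T^\circ}\sum_ja_jt_{jv}[\eta_{jv}]
$$
lies in a bounded subset of $C^u_{n+1}$ that does not depend on $z$.

It remains to check that $dy=z$. Put $z_v=(R_v)_*z$. For the empty word, $z_\varnothing=z$. Since $(R_v)_*\sigma_j\in t_{jv}K_n(U,r)$, the series $\sum_vz_v$ converges absolutely in each coordinate, again by \eqref{eq:cost}. As $dz=0$, the homotopy identity gives a telescoping sum:
$$
dy=\sum_{v\in\mathcal T^\circ}dh_vz=\sum_{v\in\mathcal T^\circ}(z_v-z_{v0}-z_{v1})=z-\sum_{i\in I'}z_{v_i}.
$$
Now $R_{v_i}$ factors through the line $\R e_i$. If $n\geq1$, this gives $z_{v_i}=0$. If $n=0$, then
$$
z_{v_i}=\sum_ja_j\sigma_j(i)[e_i]=(dz)(i)\,[e_i]=0
$$
as well.
\end{proof}

\begin{proposition}\label{prop:born}
For every $E$-module $W$ and every set $I$, restriction to the unit vectors gives $\Hom_{\Bor}(E(I),W)=W(I)$, and $\Ext^n_{\Bor}(E(I),W)=0$ for $n\geq1$.
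\end{proposition}

\begin{proof}
By Lemma~\ref{lem:flat}, $P_\bullet(E(I))$ is a flat resolution of $E(I)$, and $LP_n(E(I))=\bigcup_{w\in\W}C^w_n$, with the corresponding bounded sets. Every $w\in\W$ admits some $u\in\W$ with $u\prec w$. So Proposition~\ref{prop:fill} shows that every bounded family of cycles in
$$
\cdots\longrightarrow LP_1(E(I))\longrightarrow LP_0(E(I))\longrightarrow E(I)\longrightarrow0
$$
is the image of a bounded family; at $E(I)$ use $x\mapsto[x]$. This complex is therefore exact. In other words, $L_nE(I)=0$ for $n\geq1$, and the counit $LE(I)\to E(I)$ is an isomorphism.

Let $Q_\bullet$ be a projective resolution of $E(I)$ in $\Bor$. By the above, $LQ_\bullet$ is a projective resolution of $E(I)$ as an $E$-module. Since $E(I)$ is a projective $E$-module and $\Hom_{\Bor}(Q_\bullet,W)=\Hom_{\mathscr E}(LQ_\bullet,W)$, the result follows.
\end{proof}

\section{Restoring the topology --- Proof of $(1)\Longrightarrow(2)\Longrightarrow(3)$}\label{sec:topology}

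We pass from $\Bor$ to $\Cond$ by an analogue of Godement's resolution of a sheaf by discontinuous sections. Let $\beta J$ be the Stone--\v Cech compactification of a set $J$, and let $S_d$ be the underlying set of a Stonean space $S$. For $V\in\Cond$ and $W\in\Bor$ put
$$
V^\flat(J)=V(\beta J),\qquad W^\sharp(S)=W(S_d).
$$
Since $C(\beta J)=\ell_\infty(J)$ and $C(S)\subset\ell_\infty(S_d)$, we have $V^\flat\in\Bor$ and $W^\sharp\in\Cond$.

\begin{lemma}\label{lem:adjoint}
\leavevmode
\begin{itemize}
\item[(a)] The functors $\flat$ and $\sharp$ are exact, and $\flat$ is left adjoint to $\sharp$. Hence $\Ext^n_{\Cond}(V,W^\sharp)=\Ext^n_{\Bor}(V^\flat,W)$ for all $n$.
\item[(b)] The unit $V\to V^{\flat\sharp}$ is a monomorphism. In particular $\flat$ is faithful.
\item[(c)] The functor $\flat$ preserves tensor products. Moreover $\R[S]^\flat=\R^{(S_d)}$ and $\M(S)^\flat=E(S_d)$.
\item[(d)] If $V$ is an $\M$-module, then $V^\flat$ is an $E$-module and $V\to V^{\flat\sharp}$ is a morphism of $\M$-modules.
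\end{itemize}
\end{lemma}

\begin{proof}
(a) Exactness is clear. The unit and the counit are induced by the canonical maps $\beta S_d\to S$ and $J\to(\beta J)_d$. The triangle identities hold because $\beta$ is left adjoint to $S\mapsto S_d$. An exact functor with an exact right adjoint preserves projective resolutions, which gives the formula.

(b) Stonean spaces are projective among compact spaces \cite{gleason}, so $\beta S_d\to S$ has a continuous section.

(c) In both categories the tensor product is obtained by sheafifying the pointwise one with respect to finite partitions. The clopen partitions of $\beta J$ correspond to the finite partitions of $J$, so $\flat$ commutes with this operation. The formula for $\R[S]^\flat$ follows from the adjunction. The last formula says that a bounded family in $E(S_d)$ indexed by $J$ has a unique bounded continuous extension to $\beta J$. This holds by Lemma~\ref{lem:compact}.

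(d) The last formula of (c) means that the forgetful functor $\mathscr E_c\to\mathscr E$ has a left adjoint, given on objects by $\beta$. By uniqueness of continuous extensions, it acts in the usual way on maps of sets and on multiplication operators. So the construction in (a) applies to modules as well, and it is compatible with passing to underlying objects.
\end{proof}

\begin{proposition}\label{prop:vanish}
For every $\M$-module $V$ and every Stonean space $S$, the morphism $R\iHom(\M(S),V)\to R\iHom(\R[S],V)$ is an isomorphism. In particular,
$$
\Hom_{\Cond}(\M(S),V)=V(S),\qquad\Ext^n_{\Cond}(\M(S),V)=0\quad(n\geq1).
$$
\end{proposition}

\begin{proof}
The morphism $\R[S]\to\M(S)$ is injective, as one sees by applying $\flat$. Let $N$ be its cokernel, so that $N^\flat=E(S_d)/\R^{(S_d)}$. Tensoring with a free object is exact in both categories. We must therefore prove that
\begin{equation}\label{eq:vanish}
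\Ext^n_{\Cond}(N\otimes\R[T],V)=0
\end{equation}
for all $n\geq0$ and all Stonean $T$.

If $W$ is an $E$-module, so is the functor $W^T:J\mapsto W(T_d\times J)$. In $\Bor$, the functor $W\mapsto W^T$ is exact and right adjoint to tensoring with $\R^{(T_d)}$. By Lemma~\ref{lem:adjoint} and Proposition~\ref{prop:born},
$$
\Ext^n_{\Cond}(N\otimes\R[T],W^\sharp)=\Ext^n_{\Bor}(N^\flat\otimes\R^{(T_d)},W)=\Ext^n_{\Bor}(N^\flat,W^T)=0
$$
for all $n\geq0$.

Every $\M$-module $V$ fits into an exact sequence of $\M$-modules
$$
0\longrightarrow V\longrightarrow V^{\flat\sharp}\longrightarrow V'\longrightarrow0,
$$
and we have just seen that the middle term satisfies \eqref{eq:vanish} in all degrees. So \eqref{eq:vanish} holds for $n=0$. Moreover, the group of degree $n+1$ for $V$ is isomorphic to the group of degree $n$ for $V'$. Induction on $n$, for all modules at once, completes the proof.
\end{proof}

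\begin{corollary}\label{cor:analytic}
For every $0<p\leq1$ and every scale, $\M$ is an analytic ring structure on $\R$. The $\M$-modules form a full subcategory of $\Cond$, stable under limits, colimits and extensions. They are exactly the complete objects, and exactly the cokernels of morphisms between direct sums of spaces $\M(S)$.
\end{corollary}

\begin{proof}
Every $\M$-module has a resolution by direct sums of modules $\M(S)$. By Proposition~\ref{prop:vanish}, this resolution computes $\Hom$ and $\Ext^n$ into another module both among modules and in $\Cond$, with the same result. So the modules form a full subcategory that is stable under extensions. It is stable under limits and colimits because the forgetful functor preserves them. The description by cokernels follows.

Modules are complete by Proposition~\ref{prop:vanish}. Conversely, if $V$ is complete, the formula $V(S)=\Hom(\M(S),V)$ makes it a functor on $\mathscr E_c$.

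Finally, let $C$ be a complex as in the definition of an analytic structure. Its homology objects are $\M$-modules. By Proposition~\ref{prop:vanish}, the required isomorphism holds for each truncation $\tau_{\leq n}C$. Products are exact in $\Cond$, so $C$ is the derived limit of these truncations, and the isomorphism holds for $C$.
\end{proof}

\begin{proposition}\label{prop:quasi}
A quasi-Banach space $X$ is complete for $\M_{p,\log}$ if and only if $c_p(n;X)\lesssim w_k(n)$ for some $k$.
\end{proposition}

\begin{proof}
Assume the estimate. Let $f\in C(S,X)$ and $(\mu_t)\in\M(S)(T)$. By Lemma~\ref{lem:sum}, the function $t\mapsto\sum_s\mu_t\{s\}f(s)$ is well defined and bounded by $C\|f\|_\infty$, with $C$ independent of $f$. It is continuous when $f$ is locally constant, and hence for every $f$, by uniform approximation. This action respects matrix products, because finitely supported vectors are dense in $\ell_{w_l}$. So $X$ is an $\M$-module.

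If the estimate fails for every $k$, we can find integers $n_k$, and unit vectors $x_{ki}$ and scalars $a_{ki}$ for $i\leq n_k$, such that
$$
\sum_i|a_{ki}|^p=\frac1{w_k(n_k)},\qquad\Big\|\sum_ia_{ki}x_{ki}\Big\|^p\geq k^2 .
$$
Let $J$ be the set of pairs $(k,i)$. The null family $f(k,i)=k^{-1/p}x_{ki}$ extends continuously to $\beta J$. Put $\mu_k=\sum_ia_{ki}\delta_{(k,i)}$. The uniform distribution on $n_k$ points shows that $\|\mu_k\|_{w_l}\leq1$ for $k\geq l$. By Lemma~\ref{lem:log}, the sequence $(\mu_k)$ is bounded, so it extends to a map $\beta\N\to\M(\beta J)$. A morphism $\M(\beta J)\to X$ extending $f$ would turn this map into a continuous function $g:\beta\N\to X$ with $\|g(k)\|^p\geq k$ for all $k$. This is impossible.
\end{proof}

Take $p=1$ and $\W=\W_{\log}$. Corollary~\ref{cor:analytic} gives assertion (a) of the Theorem and the equivalence of (2) and (3). By Proposition~\ref{prop:quasi}, Banach spaces are complete, and so $(1)\Longrightarrow(2)$.

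\section{Entropies of higher order --- Proof of $(3)\Longrightarrow(1)$}\label{sec:entropy}

In \cite{serre} the Orlicz spaces are reached through complex interpolation. Here kernels and cokernels suffice. For $k=0,1,2,\dots$ consider the odd continuous function
$$
\varphi_k(s)=s\big(1+\big|\log|s|\big|\big)^k,\qquad\varphi_k(0)=0 .
$$
Each of these functions is linear up to an error of the size of the preceding one.

\begin{lemma}\label{lem:entropy}
For fixed $k$ and all real $\lambda,s,s'$,
\begin{align*}
|\varphi_{k+1}(\lambda s)-\lambda\varphi_{k+1}(s)|&\leq(k+1)\,|\varphi_{k+1}(\lambda)|\,|\varphi_k(s)|,\\
|\varphi_{k+1}(s+s')-\varphi_{k+1}(s)-\varphi_{k+1}(s')|&\lesssim|\varphi_k(s)|+|\varphi_k(s')| .
\end{align*}
\end{lemma}

\begin{proof}
Let $\lambda s\neq0$, and put $A=1+|\log|s||$, $A'=1+|\log|\lambda s||$ and $b=|\log|\lambda||$. Then $|A'-A|\leq b$ and $A\geq1$, so
$$
|(A')^{k+1}-A^{k+1}|\leq(k+1)\,b\,(A+b)^k\leq(k+1)(1+b)^{k+1}A^k .
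$$
Multiplying by $|\lambda s|$ gives the first inequality. For the second we may assume that $s'=\lambda s$ with $|\lambda|\leq1$. Apply the first inequality to $1+\lambda$ and to $\lambda$, and subtract.
\end{proof}

\begin{proposition}\label{prop:generate}
Let $\mathbf C$ be a full subcategory of $\Cond$ that contains $\ell_p$ and is stable under limits and colimits. Then $\mathbf C$ contains every $\M_{p,\log}(S)$, and hence every $\M_{p,\log}$-module.
\end{proposition}

\begin{proof}
The line is a retract of $\ell_p$, so $\mathbf C$ contains $G=\prod_{\mathcal A}\R^{\mathcal A}$, where $\mathcal A$ runs over the finite clopen partitions of $S$. An element of $G(T)$ is a family of continuous functions $g_{\mathcal A}:T\to\R^{\mathcal A}$. Define a subobject $H\subset G$ by the condition
$$
\sup_{\mathcal A}\,\sup_{t\in T}\|g_{\mathcal A}(t)\|_p<\infty .
$$

We first show that $H\in\mathbf C$. For each sequence of partitions $(\mathcal A_n)$, consider the morphism $g\mapsto(2^{-n}g_{\mathcal A_n})_n$ from $G$ to $\prod_n\R^{\mathcal A_n}$. The preimage of $\ell_p(\bigsqcup_n\mathcal A_n)$ under this morphism is a pullback, so it belongs to $\mathbf C$. If $g\in H(T)$, its image is a continuous $\ell_p$-valued function, by uniform convergence. If $g\notin H(T)$, its image is unbounded in $\ell_p$ for a suitable sequence $(\mathcal A_n)$. Hence $H$ is the intersection of all these preimages. Thus $H$ and $G/H$ belong to $\mathbf C$.

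The space $F=\varprojlim_{\mathcal A}\R^{\mathcal A}$ also belongs to $\mathbf C$. An element of $F(T)$ is a continuous family $(\mu_t)$ of finitely additive measures. Define natural maps, nonlinear for $k\geq1$, by
$$
\Phi_k:F(T)\to G(T),\qquad(\Phi_k\mu)_{\mathcal A}(t)=\big(\varphi_k(\mu_t(A))\big)_{A\in\mathcal A},
$$
and put $F_k(T)=\Phi_k^{-1}(H(T))$. Since $|\varphi_k|\leq|\varphi_{k+1}|$, these sets decrease with $k$.

We prove by induction that $F_k$ is a subobject of $F$ that belongs to $\mathbf C$. The map $\Phi_0$ is linear, and $F_0$ is the kernel of the induced morphism $F\to G/H$. Suppose that the assertion holds for $k$. By Lemma~\ref{lem:entropy}, the map
$$
F_k(T)\longrightarrow G(T)/H(T)
$$
induced by $\Phi_{k+1}$ is additive and commutes with multiplication by $C(T)$. It therefore defines a morphism $F_k\to G/H$ in $\Cond$. The kernel of this morphism is $F_{k+1}$.

It follows that $\bigcap_kF_k\in\mathbf C$. By Lemma~\ref{lem:log}, a family $(\mu_t)$ lies in this intersection if and only if $\sup_{t,\mathcal A}\|(\mu_t)_{\mathcal A}\|_w<\infty$ for some $w\in\W_{\log}$. By Lemma~\ref{lem:compact}, the intersection is $\M_{p,\log}(S)$.
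\end{proof}

\begin{proof}[End of the proof of the Theorem]
Proposition~\ref{prop:generate}, with $p=1$, gives $(3)\Longrightarrow(1)$.

To prove (b), consider the complete objects of any analytic ring structure on $\R$. They include $\R$, and hence $\iHom(\R[\beta I],\R)=\ell_\infty(I)$ for every $I$. Embedding $\ell_1$ in $\ell_\infty$, and $\ell_\infty/\ell_1$ in some $\ell_\infty(I)$, exhibits $\ell_1$ as the kernel of an operator between two such spaces. So $\ell_1$ is complete, and Proposition~\ref{prop:generate} applies.

Assertion (c) follows from Proposition~\ref{prop:quasi} and the theorem of \cite{serre} quoted in the Introduction.
\end{proof}

\section{Miscellaneous consequences and a question}\label{sec:misc}

\subsection{The condensed closure of $p$-Banach spaces}
We have worked with an arbitrary $p$, and Proposition~\ref{prop:generate} used neither extensions nor any space other than $\ell_p$. So we have also proved the following.

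\begin{theorem*}
Let $0<p\leq1$. For a condensed vector space $V$ the following are equivalent:
\begin{itemize}
\item $V$ lies in the closure of the $p$-Banach spaces under limits, colimits and extensions.
\item $V$ lies in the closure of the single space $\ell_p$ under limits and colimits.
\item $V$ is complete for the analytic ring $(\R,\M_{p,\log})$.
\end{itemize}
\end{theorem*}

\subsection{Between the logarithmic and the liquid structures}
For $0<\alpha\leq1$, the weights $\exp(\varepsilon\log^\alpha t)$, $\varepsilon>0$, form a scale contained in $\W_{\log}$. By Corollary~\ref{cor:analytic}, each of these scales defines an analytic ring structure on $\R$. For $\alpha=1$ it is the $p$-liquid structure.

These structures differ from each other and from $\M_{p,\log}$. Indeed, let $x$ have $n$ coordinates equal to $n^{-1/p}$ and the others zero. Any distribution is at most $2/n$ on at least half of the support of $x$, so
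$$
\tfrac12w(n/2)\leq\|x\|_w^p\leq w(n)\qquad(n\geq2).
$$
Hence the scales in question have different bounded sets. On the other hand, the complete objects of an analytic structure determine its free objects, together with the integrals of continuous functions. For $p=1$ we thus obtain a chain of continuum many analytic structures strictly between the $1$-liquid structure and the finest one.

\subsection{Longer exact sequences of quasi-Banach spaces}
Let $\Ext^n_{\mathbf Q}(X,Y)$ be the Yoneda group of exact sequences
$$
0\longrightarrow Y\longrightarrow Z_{n-1}\longrightarrow\cdots\longrightarrow Z_0\longrightarrow X\longrightarrow0
$$
of quasi-Banach spaces. By the open mapping theorem, such a sequence is also exact in $\Bor$.

We shall use the following standard consequence of dimension shifting. Consider a morphism between two contravariant cohomological $\delta$-functors on an exact category. Suppose that it is bijective in degree $0$ and that, for both functors, every class of positive degree vanishes after pullback along some quotient map. Then the morphism is bijective in all degrees. Yoneda groups always have this vanishing property.

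\begin{lemma}\label{lem:yoneda}
$\Ext^n_{\mathbf Q}(X,Y)=\Ext^n_{\Bor}(X,Y)$ for all quasi-Banach spaces $X,Y$ and all $n$.
\end{lemma}

\begin{proof}
Choose $p$ so that $X$ and $Y$ have equivalent $p$-norms, and use the liquid scale. Then $Y$ is an $E$-module. If $I$ is the unit ball of $X$ and $q<p$, the natural quotient map $\ell_q(I)\to X$ factors through $E(I)$. By Proposition~\ref{prop:born}, it kills $\Ext^n_{\Bor}(X,Y)$ for $n\geq1$.
\end{proof}

The Serre closure is defined by means of short exact sequences. It turns out to account for the longer ones too.

\begin{corollary}
Let $X,Y\in\langle\mathbf B\rangle$ and $n\geq1$. Every class in $\Ext^n_{\mathbf Q}(X,Y)$ vanishes after pullback along some quotient map $\ell(I,f_l)\to X$. Consequently,
$$
\Ext^n_{\langle\mathbf B\rangle}(X,Y)=\Ext^n_{\mathbf Q}(X,Y).
$$
\end{corollary}

\begin{proof}
Take $p=1$, and choose $k$ so large that the conclusion of Lemma~\ref{lem:sum} holds with the weight $u=w_k$ for both $X$ and $Y$. Then $X$ is a quotient of some $\ell_u(I)$, so we may assume that $X=\ell_u(I)$.

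Let $\xi$ be the class of an exact sequence as above. Using bounded homogeneous sections of quotient maps, we lift the identity of $X$ to a bounded chain map from $P_\bullet(X)$ to that sequence. So $\xi$ is represented in the derived category of $\Bor$ by a bounded linear map $\phi:P_n(X)\to Y$ with $\phi d=0$. By Lemma~\ref{lem:sum}, $\phi$ extends by summation to $C^u_n$, and still $\phi d=0$.

Choose weights $u=u_{n+1}\prec u_n\prec\dots\prec u_0=w_l$, all of them powers of $1+\log t$. Let $D^j$ be the complex whose term in degree $m\geq1$ is $C^{u_j}_m$, and whose term in degree $0$ is the space of cycles of $C_0^{u_j}$. There is a chain map $P_\bullet(\ell_{u_0}(I))\to D^0$, given by inclusion in positive degrees and by $[x]\mapsto[x]-\sum_ix_i[e_i]$ in degree $0$. The pullback of $\xi$ along the inclusion $\ell_{u_0}(I)\to\ell_u(I)$ is the composite
$$
P_\bullet(\ell_{u_0}(I))\longrightarrow D^0\longrightarrow D^1\longrightarrow\cdots\longrightarrow D^{n+1}\stackrel{\phi}\longrightarrow Y[n].
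$$
By Proposition~\ref{prop:fill}, each inclusion $D^j\to D^{j+1}$ is zero on homology. By induction on $j$, the map $D^0\to D^j$ therefore factors through the truncation $\tau_{\geq j}D^j$ in the derived category. There is no nonzero morphism from $\tau_{\geq n+1}D^{n+1}$ to $Y[n]$, so the composite vanishes.

Finally, take for $I$ the unit ball of the original space $X$. The composite $\ell_{u_0}(I)\to\ell_u(I)\to X$ is then a quotient map, and $\ell_{u_0}(I)=\ell(I,f_l)$. Lemma~\ref{lem:yoneda} gives the first assertion. The second follows by dimension shifting, since $\ell(I,f_l)\in\langle\mathbf B\rangle$ by \cite{serre}.
\end{proof}

Kalton proved in \cite{kalton78} that every extension of $\ell_q$ by a $p$-Banach space splits when $q<p$. The same holds in every degree. This is the quasi-Banach counterpart of the vanishing theorem of Clausen and Scholze stated in \cite{lte}.

\begin{corollary}
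If $0<q<p\leq1$ and $Y$ is a $p$-Banach space, then $\Ext^n_{\mathbf Q}(\ell_q(I),Y)=0$ for all $n\geq1$.
\end{corollary}

\begin{proof}
Use the liquid scale. By Lemma~\ref{lem:yoneda} and the argument of Proposition~\ref{prop:born}, it suffices to show that $LP_\bullet(\ell_q(I))$ is a resolution of $E(I)$. The augmentation has the bounded section $x\mapsto\sum_ix_i[e_i]$.

To fill cycles we follow the proof of Proposition~\ref{prop:fill}. Now $\|x_j\|_q\leq1$, and $\|a\|_s\leq1$ for some fixed $s\in(q,p)$. Build the code from $\pi_j=|a_j|^s$ and $\pi_{ji}=x_{ji}^q$. Put $t_{jv}=\|R_vx_j\|_q$, and let $U$ be the unit ball of $\ell_q(I)$. Only \eqref{eq:cost} needs a substitute.

Since $\rho_i\leq2^{1-m_i}$, we have $\sum_{i\in I_v}\rho_i\leq2^{1-|v|}$, where $|v|$ is the length of $v$. Hence $t_{jv}^q\leq2^{1-|v|}/\pi_j$. Also $\sum_{|v|=m}t_{jv}^q\leq1$ for each $m$. For fixed $s'\in(s,p)$ it follows that
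$$
\sum_vt_{jv}^{s'}\leq\sum_{m\geq0}\min\big(1,2^{1-m}/\pi_j\big)^{s'/q-1}\lesssim1+\log(1/\pi_j).
$$
Therefore $\sum_{j,v}|a_jt_{jv}|^{s'}\lesssim\sum_j|a_j|^s\leq1$, so the coefficients of the filling are bounded for the liquid scale.
\end{proof}

\subsection{Other analytic structures}
We have found the finest analytic ring structure on $\R$ and many others, but we have not classified them. A natural next question is which symmetric sequence spaces, with which bounded sets, give analytic structures. Section~\ref{sec:entropy} shows that stability under multiplication by $\log|x|$ is the relevant obstruction for $\ell_p$. Our definition of a scale also requires room to take roots of the weights, and we do not know how far that requirement can be weakened.

\end{document}
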